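\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Walk}{\mathrm{Walk}}
\newcommand{\Visit}{\mathrm{Visit}}

\begin{document}
\title[Exact sampling of forests]{Exact sampling of forests in linear time and the zeros of multi-affine polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

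\begin{abstract}
We give an analogue of Wilson's algorithm for unrooted forests. It produces an exactly uniform forest of any graph with $n$ vertices and $m$ edges, and its expected number of steps is $n+2m$. For the random-cluster model with $0<q\leq 1$ and arbitrary edge probabilities we obtain an exact sampler with expected running time $O((n+m)/q)$. Both results rest on identities that express the partition function as a value of a multi-affine polynomial, whose reciprocal is the generating function of the running time. For forests the zeros of this polynomial are located by the Grace--Walsh--Szeg\H{o} theorem. Finally, we extend the method to negative $q$, and obtain a randomized approximation scheme for the number of strong orientations of graphs of logarithmic diameter.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $G=(V,E)$ be a simple graph with $n$ vertices and $m$ edges. Given a natural probability measure on the subsets of $E$, we ask how fast one can generate a sample with exactly that law. For spanning trees, Wilson's algorithm \cite{Wi} does this with loop-erased random walks, and its running time is described by a determinant \cite{Ma}. In this paper we treat two families of measures for which no determinant is available.

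A \emph{forest} is an acyclic subset of $E$. Its \emph{trees} are its components, isolated vertices included. Given weights $\beta_e>0$, the \emph{arboreal gas} gives a forest $F$ probability proportional to $\beta^F=\prod_{e\in F}\beta_e$. When all weights are $1$ this is the uniform forest. Given $p_e\in[0,1]$ and $q>0$, the \emph{random-cluster measure} $\phi_{p,q}$ gives $A\subseteq E$ probability proportional to
$$
\PP_p(A)\,q^{k(A)},\qquad \PP_p(A)=\prod_{e\in A}p_e\prod_{e\notin A}(1-p_e),
$$
where $k(A)$ is the number of components of $(V,A)$.

For $q<1$ the monotonicity behind coupling from the past \cite{PW} is lost. Even approximate sampling of forests was long confined to special classes such as dense graphs \cite{An}, until Anari, Liu, Oveis Gharan and Vinzant \cite{ALOV} proved rapid mixing for both models by means of log-concave polynomials. The best general results known to us are the following.
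\begin{itemize}
\item Forests can be sampled with total variation error $\varepsilon$ in time $O(m\log m\log (m/\varepsilon))$ \cite{ALOVV}. There is a similar approximate sampler for $q\leq 1$ \cite{CGZZ}.
\item Exact samplers with polynomial running time can be derived from such chains, by running them until the error is exponentially small \cite{GLMP}.
\end{itemize}
Exact algorithms in the style of Wilson exist for rooted forests, for connected spanning subgraphs \cite{GP,GuJ,GH} and for bases of bicircular matroids \cite{GuJ2}; see \cite{GJL} for a general framework. They leave the following problem open.

\begin{problem}\label{main}
Is there an analogue of Wilson's algorithm for the uniform forest, and for the random-cluster model with fixed $0<q<1$? In particular, can these measures be sampled exactly, on every graph, in expected time $O(n+m)$?
\end{problem}

We answer both questions in the affirmative, in Theorems \ref{forest} and \ref{rc}. For the uniform forest the algorithm is Wilson's with one extra move. At a vertex of degree $d$, the loop-erased walk has $d+1$ equally likely options: it follows one of the $d$ edges, or it takes one step back along its current path. If it steps back from its starting vertex, that vertex founds a new tree.

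Our strategy resembles that of Br\"and\'en \cite{Br}. He studies a non-linear transformation through an identity that turns it into a multi-affine polynomial in new variables, and he locates the zeros of that polynomial by the Grace--Walsh--Szeg\H{o} theorem. Here the obstacle is the global weight, acyclicity or $q^{k(A)}$. Theorems \ref{id-forest} and \ref{id-rc} trade it for a multi-affine polynomial with one variable for each vertex. These identities give the correctness of the algorithms and their expected running times. The Grace--Walsh--Szeg\H{o} theorem enters in Section \ref{zeros}, where it yields the law of the running time for forests.

Section \ref{apps} contains applications to counting. In Section \ref{neg} we pass to negative $q$, that is, to the Tutte polynomial $T_G(a,b)$ with $0\leq a<1<b$. There our result is only partial: the running time is exponential in the diameter of $G$.

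Throughout, an arithmetic operation on the weights, a biased coin toss, and a draw from a distribution tabulated in advance each cost one unit of time.

\section{A multi-affine identity for forests}\label{ident}
We write $R+x$ for $R\cup\{x\}$, and $\bh^U$ for $\prod_{u\in U}h_u$. Suppose that a real number $w(S)$ is given for each non-empty $S\subseteq V$. For $R\subseteq V$ define
\begin{equation}\label{phi}
\Phi_R(\bt)=\sum_{\mathcal S}\ \prod_{S\in\mathcal S}\bigl(-w(S)\bigr)\prod_{u\notin R\,\cup\,\bigcup\mathcal S}t_u ,
\end{equation}
where $\mathcal S$ runs over all families of pairwise disjoint non-empty subsets of $V\setminus R$. These are the usual polynomials of a polymer gas, see \cite{SS}. They are \emph{multi-affine}, that is, of degree at most one in each variable. Moreover $\Phi_V=1$, and for $x\notin R$ we have $\partial\Phi_R/\partial t_x=\Phi_{R+x}$ and
\begin{equation}\label{rec}
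\Phi_R=t_x\Phi_{R+x}-\sum_{x\in S\subseteq V\setminus R}w(S)\,\Phi_{R\cup S}.
\end{equation}
By Taylor's formula,
\begin{equation}\label{taylor}
\Phi_R(\bs+\bh)=\sum_{U\subseteq V\setminus R}\Phi_{R\cup U}(\bs)\,\bh^U .
\end{equation}

Now consider the arboreal gas, with $\beta_{uv}=0$ when $uv\notin E$. Let $\FF(R)$ be the set of forests in which no tree contains two vertices of $R$, and put
$$
Z(R)=\sum_{F\in\FF(R)}\beta^F,\qquad s_u=1+\sum_{v}\beta_{uv}.
$$
If $|R|\leq1$, then $\FF(R)$ consists of all forests. Choose the weights
$$
w(\{u\})=0,\qquad w(\{u,v\})=\beta_{uv}+\beta_{uv}^2,\qquad w(S)=2\sum_C\beta^C\quad(|S|\geq3),
$$
where $C$ runs over the cycles of $G$ with vertex set $S$.

\begin{theorem}\label{id-forest}
For every $R\subseteq V$,
\begin{equation}\label{eq-forest}
\Phi_R(\bs+\bh)=\sum_{F\in\FF(R)}\beta^F\prod_{T\cap R=\emptyset}\Bigl(1+\sum_{u\in T}h_u\Bigr),
\end{equation}
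where the product is over the trees of $F$ that avoid $R$. In particular $\Phi_R(\bs)=Z(R)$, and $\Phi_R(\bt)>0$ whenever $t_u\geq s_u$ for all $u$.
\end{theorem}

\begin{proof}
Let $x\notin R$. An \emph{$R$-path from $x$} is a self-avoiding path that starts at $x$ and meets $R$ exactly in its last vertex. For such a path $P$, let $R\cup P$ be the union of $R$ with its vertex set.

A forest of $\FF(R)$ in which $x$ is not joined to $R$ is the same thing as a forest of $\FF(R+x)$. Any other forest of $\FF(R)$ contains a unique $R$-path $P$ from $x$. Removing the edges of $P$ is a bijection from the forests of $\FF(R)$ that contain $P$ onto $\FF(R\cup P)$. Hence
\begin{equation}\label{path}
Z(R)=Z(R+x)+\sum_{P}\beta^PZ(R\cup P),
\end{equation}
summed over the $R$-paths from $x$.

Next, any function $f$ on the subsets of $V$ satisfies
\begin{equation}\label{loops}
\sum_{v\notin R+x}\beta_{xv}\Bigl(f(R+x+v)+\sum_{Q}\beta^{Q}f(R\cup Q)\Bigr)=\sum_{x\in S\subseteq V\setminus R}w(S)f(R\cup S),
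\end{equation}
where $Q$ runs over the $(R+x)$-paths from $v$ that end at $x$. Indeed, the first term and the path $Q=(v,x)$ account for $w(\{x,v\})$. The longer paths produce each cycle through $x$ in $V\setminus R$ once in each direction.

Write $s_xZ(R+x)=Z(R+x)+\sum_v\beta_{xv}Z(R+x)$. In each term with $v\notin R+x$, expand $Z(R+x)$ by \eqref{path} at the vertex $v$. The terms with $v\in R$, and those in which the path from $v$ ends in $R$, correspond bijectively to the $R$-paths from $x$. Together with $Z(R+x)$ they add up to $Z(R)$. The remaining terms form the left side of \eqref{loops} with $f=Z$.

Thus $Z(R)$ satisfies \eqref{rec} with $\bt=\bs$. Since $Z(V)=1$, we get $\Phi_R(\bs)=Z(R)$. Now \eqref{eq-forest} follows from \eqref{taylor}, because $F\in\FF(R)$ lies in $\FF(R\cup U)$ exactly when $U$ has at most one vertex in each tree avoiding $R$, and none in the other trees.
\end{proof}

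The polynomial has a second description. Let $B_R=(\beta_{uv})_{u,v\notin R}$ and $\partial_u=\partial/\partial t_u$. The cycle expansion of $\det(\operatorname{diag}(\bt)-B_R)$ is \eqref{phi} with $\beta_{uv}^2$ in place of $w(\{u,v\})$. Therefore
\begin{equation}\label{det}
\Phi_R(\bt)=\prod_{uv\in E}(1-\beta_{uv}\partial_u\partial_v)\,\det\bigl(\operatorname{diag}(\bt)-B_R\bigr).
\end{equation}
In this form, Theorem \ref{id-forest} is a version of the fermionic formula of Caracciolo, Jacobsen, Saleur, Sokal and Sportiello \cite{CJSSS}. What matters for us is that all the weights $w(S)$ are non-negative, so that \eqref{rec} can be read as a rejection step.

\section{A backtracking walk and Problem \ref{main} for forests}\label{walk}
For $x\notin R$, the procedure $\Walk(R,x)$ maintains a self-avoiding path in $V\setminus R$, initially $(x)$. Let $u$ be the last vertex of the path. One \emph{step from $u$} is the following.
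\begin{itemize}
\item With probability $1/s_u$, delete $u$ from the path. If the path is now empty, the walk \emph{dies}.
\item With probability $\beta_{uv}/s_u$, choose the neighbour $v$.
\begin{itemize}
\item If $v\in R$, append $v$ and \emph{return} the path.
\item If $v$ is already on the path, delete all vertices after $v$.
\item Otherwise append $v$.
\end{itemize}
\end{itemize}
Let $N_u$ be the number of steps from $u$. Fix $\bt$ with $t_u\geq s_u$ for all $u$, and put $W=\prod_u(s_u/t_u)^{N_u}$.

\begin{proposition}\label{onewalk}
$\Walk(R,x)$ stops almost surely, and for each $R$-path $P$ from $x$,
$$
\EE[W;\text{ the walk dies}]=\frac{\Phi_{R+x}(\bt)}{\Phi_R(\bt)},\qquad
\EE[W;\text{ the walk returns }P]=\frac{\beta^P\Phi_{R\cup P}(\bt)}{\Phi_R(\bt)}.
$$
\end{proposition}

\begin{proof}
We use induction on $|V\setminus R|$. Cut the run into \emph{attempts}, a new one beginning whenever the path is $(x)$. An attempt \emph{fails} if it ends with the path $(x)$, and \emph{succeeds} if it ends the walk. The attempts are independent and identically distributed.

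Suppose that an attempt begins with a step to $v\notin R$. The rest of the attempt is then a run of $\Walk(R+x,v)$. If that walk dies, or returns a path ending at $x$, the attempt fails. If it returns a path ending in $R$, then $\Walk(R,x)$ returns that path preceded by $x$.

By the induction hypothesis, the expectation of $W$ over a single attempt is
$$
\frac{\Phi_{R+x}}{t_x\Phi_{R+x}}\ \text{ on the event of dying},\qquad
\frac{\beta^P\Phi_{R\cup P}}{t_x\Phi_{R+x}}\ \text{ on the event of returning }P .
$$
By \eqref{loops} and \eqref{rec}, on the event of failing it is
$$
\frac1{t_x\Phi_{R+x}}\sum_{x\in S\subseteq V\setminus R}w(S)\Phi_{R\cup S}=1-\alpha,\qquad\text{where }\alpha=\frac{\Phi_R}{t_x\Phi_{R+x}}>0 .
$$
Taking $\bt=\bs$ shows that an attempt succeeds with positive probability, so the walk stops. Summing over the number of failed attempts divides the first two expressions by $\alpha$, which gives the formulas.
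\end{proof}

The \emph{forest algorithm} starts from a set $R=R_0$ and from $F=\emptyset$. As long as $R\neq V$, it runs $\Walk(R,x)$ from the first vertex $x\notin R$, in some fixed order. If a path is returned, its edges are added to $F$ and its vertices to $R$. If the walk dies, $x$ is added to $R$. From now on $N_u$ and $W$ refer to the entire run.

\begin{theorem}\label{forest}
For every $F\in\FF(R_0)$,
\begin{equation}\label{gf-forest}
\EE[W;\text{ the output is }F]=\frac{\beta^F}{\Phi_{R_0}(\bt)} .
\end{equation}
Hence the output is $F$ with probability $\beta^F/Z(R_0)$, the output is independent of $(N_u)_{u\in V}$, and
$$
\EE N_u=s_u\,\frac{Z(R_0+u)}{Z(R_0)}\qquad(u\notin R_0).
$$
In particular, for $R_0=\emptyset$ the algorithm samples the arboreal gas exactly, and the expected number of steps is $n+2\sum_e\beta_e$. A uniform forest is generated in expected time $O(n+m)$.
\end{theorem}

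\begin{proof}
By the bijections behind \eqref{path}, each $F\in\FF(R_0)$ is produced by exactly one sequence of outcomes of the walks. Multiply the corresponding expressions of Proposition \ref{onewalk}. The product telescopes to \eqref{gf-forest}.

Setting $\bt=\bs$ gives the law of the output. Since \eqref{gf-forest} is a function of $F$ times a function of $\bt$, the independence follows, and
\begin{equation}\label{pgf}
\EE\prod_uz_u^{N_u}=\frac{Z(R_0)}{\Phi_{R_0}(\bs/\bz)}\qquad(0<z_u\leq1),
\end{equation}
where $\bs/\bz=(s_u/z_u)_u$. Differentiating at $\bz=\one$ gives $\EE N_u$. For $R_0=\emptyset$ we have $Z(\{u\})=Z(\emptyset)$, so $\EE N_u=s_u$.

Finally, keep the path on a stack and flag its vertices. Each deletion undoes an earlier insertion, so the running time is proportional to the number of steps.
\end{proof}

\begin{example}
Let $G=K_4$, $\beta\equiv1$ and $R=\{r\}$. Let $c$ be the probability that the walk, started from a path $(x,u)$, reaches $r$ before its path is $(x)$. Then $c=\frac14+\frac14(\frac14+\frac c2)$, so $c=5/14$, and $\Walk(R,x)$ dies with probability $1/(2+2c)=14/38$. Indeed $K_4$ has $38$ forests, and $14$ of them separate $x$ from $r$.
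\end{example}

\section{The random-cluster model}\label{cluster}
In this section $k_R(A)$ is the number of components of $(V,A)$ that avoid $R$, and
$$
Z(R)=\sum_{A\subseteq E}\PP_p(A)\,q^{k_R(A)}.
$$
Until further notice $q$ is any real number. Replace each edge $uv$ by the two arcs $u\to v$ and $v\to u$. Let $D$ be the random set of arcs that contains each of them independently with probability $p_{uv}$, and let $\vec\PP$ and $\vec\EE$ refer to its law.

Fix an order on $V$, a set $R$, and a list $L$ that contains every vertex of $V\setminus R$ at least once. The \emph{search} is the following depth-first search of $D$. Initially the vertices of $R$ are marked. We go through $L$ and visit each vertex that is unmarked when its turn comes. To \emph{visit} $x$, we mark it, go through the arcs $x\to v$ of $D$ in order, and visit $v$ if it is unmarked.

Let $S_x$ be the set of vertices marked during the visit of $x$, including $x$. All of them can be reached from $x$, and every arc of $D$ leaving $S_x$ ends at a vertex marked before $x$. Call $x\notin R$ \emph{closed} if no arc of $D$ leaves $S_x$. Equivalently, no vertex marked before $x$ can be reached from $x$. Let $\kappa(D)$ be the number of closed vertices.

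The next lemma refines a classical coupling of directed and undirected percolation \cite{McD}, which was used for connected subgraphs in \cite{GuJ}.

\begin{lemma}\label{couple}
There is a map $D\mapsto A(D)\subseteq E$, computable in time $O(n+m)$, such that $k_R(A(D))=\kappa(D)$, and such that $A(D)$ has law $\PP_p$ when $D$ has law $\vec\PP$. Consequently $\vec\EE\,q^{\kappa(D)}=Z(R)$, for every choice of $L$.
\end{lemma}

\begin{proof}
We process the vertices one at a time, using a queue that initially holds $R$. When $u$ is taken from the queue and processed, we reveal both arcs between $u$ and each unprocessed neighbour $v$. If $v\to u$ lies in $D$, we put $uv$ in $A(D)$, and we add $v$ to the queue unless it is there already. Whenever the queue is empty, we begin a new \emph{round} by inserting the unprocessed vertex that is marked first by the search. The initial round, which is empty if $R=\emptyset$, is round $0$.

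The next vertex to be processed is always determined by the arcs revealed so far. This needs checking only at the start of a round. At that time all arcs out of processed vertices have been revealed, and the search inspects no other arcs before it first marks an unprocessed vertex. So each edge $e$ is decided exactly once, by an arc which, given the past, lies in $D$ with probability $p_e$. Hence $A(D)$ has law $\PP_p$.

An edge of $A(D)$ joins two vertices of the same round. Every vertex is joined in $A(D)$ to the first vertex of its round, or to $R$ in round $0$. Thus $k_R(A(D))$ is the number of rounds other than round $0$.

It remains to show that these rounds start exactly at the closed vertices. At the end of a round, no arc of $D$ goes from an unprocessed vertex to a processed one. If $x$ starts a round, then all vertices marked before $x$ have been processed, so $x$ is closed. Conversely, a vertex $x\notin R$ that does not start a round can reach either $R$ or the first vertex of its round. That vertex is marked before $x$, so $x$ is not closed.
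\end{proof}

For $x\in S\subseteq V$, let $\mathcal E_x(S)$ be the event that $S$ is the set of vertices that can be reached from $x$ in $D$. Suppose that $R\cap S=\emptyset$ and that $L$ begins with $x$. Then $\mathcal E_x(S)$ says that $S_x=S$ and that $x$ is closed. On this event, the number $\kappa'$ of closed vertices in $S\setminus\{x\}$ depends only on $x$ and the arcs out of $S$. Put
$$
w_x(S)=(1-q)\,\vec\EE\bigl[q^{\kappa'};\,\mathcal E_x(S)\bigr].
$$

\begin{theorem}\label{id-rc}
The number $w(S)=w_x(S)$ does not depend on the choice of $x\in S$. With these weights in \eqref{phi},
\begin{equation}\label{eq-rc}
\Phi_R(\one+\bh)=\sum_{U\subseteq V\setminus R}Z(R\cup U)\,\bh^U .
\end{equation}
\end{theorem}

\begin{proof}
Let $x\notin R$, let $L$ begin with $x$, and let $\kappa''$ be the number of closed vertices other than $x$. Then
$$
q^{\kappa}=q^{\kappa''}-(1-q)\,q^{\kappa''}\mathbf 1\{x\text{ is closed}\}.
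$$
Condition on the arcs out of $x$. The rest of the search is then the search with initial set $R+x$, whose list consists of the heads of these arcs followed by $L$. Lemma \ref{couple} gives $\vec\EE\,q^{\kappa''}=Z(R+x)$.

Similarly, condition on arcs out of $S$ for which $\mathcal E_x(S)$ holds. After the visit of $x$, the search is one with initial set $R\cup S$. Applying Lemma \ref{couple} again, we obtain
\begin{equation}\label{rec-rc}
Z(R)=Z(R+x)-\sum_{x\in S\subseteq V\setminus R}w_x(S)\,Z(R\cup S).
\end{equation}

The value $\Phi_{V\setminus U}(\one)$ equals $-w(U)$ plus a polynomial in the weights of proper subsets of $U$. So there are unique numbers $w(S)$ for which $\Phi_R(\one)=Z(R)$ for all $R$. Compare \eqref{rec} with \eqref{rec-rc} for $R=V\setminus U$. Induction on $|U|$ gives $w_x(U)=w(U)$ for all $x\in U$. Now \eqref{eq-rc} is \eqref{taylor}.
\end{proof}

Assume from here on that $0<q\leq1$. The \emph{cluster algorithm} performs the search, draws the arcs as it goes, and repeats a visit when necessary. It starts with a marked set $R_0$, and calls $\Visit(x)$ for each vertex of $L$ that is unmarked when its turn comes. The procedure $\Visit(x)$ repeats the following \emph{attempt} until it succeeds.
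\begin{enumerate}
\item Mark $x$ and draw the arcs out of $x$ afresh.
\item Go through the arcs $x\to v$ just drawn, in order, and call $\Visit(v)$ if $v$ is unmarked. Let $S$ consist of $x$ and the vertices that these calls leave marked.
\item If some arc leaves $S$, succeed. Otherwise succeed with probability $q$. In case of failure, unmark $S$ and discard all arcs out of $S$.
\end{enumerate}
At the end the arcs out of $R_0$ are drawn, which completes a set $D$, and the output is $A(D)$. For $q=0$ this procedure is essentially the implementation by Guo and He \cite{GH} of the cluster-popping algorithm of Gorodezky and Pak \cite{GP}.

Let $N_u$ be the total number of attempts at $u$. Fix $\bt$ with all $t_u\ge1$, and put $W=\prod_ut_u^{-N_u}$.

\begin{theorem}\label{rc}
The cluster algorithm stops almost surely, and
\begin{equation}\label{gf-rc}
\EE[W;\text{ the final set of arcs is }D]=\frac{\vec\PP(D)\,q^{\kappa(D)}}{\Phi_{R_0}(\bt)} .
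\end{equation}
Hence the output is independent of $(N_u)_{u\in V}$, and $\EE N_u=Z(R_0+u)/Z(R_0)$ for $u\notin R_0$. If $|R_0|\leq1$, the output has law $\phi_{p,q}$. If $R_0=\emptyset$, then $\EE N_u=1/q$ for every $u$, and the expected running time is $O((n+m)/q)$.
\end{theorem}

\begin{proof}
By \eqref{eq-rc}, $\Phi_R(\bt)>0$ for all $R$. Suppose that $\Visit(x)$ is called when the marked set is $R$. Its result is a \emph{record} $\gamma$. This consists of a set $S\ni x$ disjoint from $R$, together with arcs out of the vertices of $S$, such that $S$ is the set of vertices that can be reached from $x$ without entering $R$.

Let $\pi(\gamma)$ be the $\vec\PP$-probability that the arcs out of $S$ are those of $\gamma$, multiplied by $q$ for each closed vertex of $S$. Let $\pi'(\gamma)$ be the same product with no factor for $x$. We claim that the call stops almost surely and that, counting only the attempts made during the call,
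\begin{equation}\label{record}
\EE[W;\text{ the result is }\gamma]=\pi(\gamma)\,\frac{\Phi_{R\cup S}}{\Phi_R}.
\end{equation}

We use induction on $|V\setminus R|$. A record determines the arcs out of $x$ and the results of the calls in step (2), and is determined by them. Apply \eqref{record} to these calls, whose marked sets increase from $R+x$ to $R\cup S$. The product telescopes. So the expectation of $W$ over one attempt, on the event that $\gamma$ is presented to step (3), is
$$
\pi'(\gamma)\,\frac{\Phi_{R\cup S}}{t_x\Phi_{R+x}} .
$$
On the further event of success, $\pi'(\gamma)$ is replaced by $\pi(\gamma)$. Failure has probability $1-q$ when $x$ is closed, and is impossible otherwise. By the definition of $w_x(S)$, Theorem \ref{id-rc} and \eqref{rec}, the expectation of $W$ on the event of failure is
$$
\frac1{t_x\Phi_{R+x}}\sum_{x\in S\subseteq V\setminus R}w(S)\Phi_{R\cup S}=1-\alpha,\qquad \alpha=\frac{\Phi_R}{t_x\Phi_{R+x}}>0 .
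$$
The claim follows as in Proposition \ref{onewalk}.

Multiplying \eqref{record} over the calls made from $L$ gives \eqref{gf-rc}. The independence and the value of $\EE N_u$ follow as in Theorem \ref{forest}. At $\bt=\one$, Lemma \ref{couple} shows that the output is $A$ with probability $\PP_p(A)q^{k_{R_0}(A)}/Z(R_0)$. This is $\phi_{p,q}(A)$ when $|R_0|\leq 1$. Also $Z(\emptyset)=qZ(\{u\})$.

For the implementation, keep the marked vertices on a stack. As in Tarjan's algorithm \cite{Ta}, let each call report the lowest stack position hit by an arc of its record. The test in step (3) then takes constant time. Unmarking costs no more than marking did, so the total time is $O\bigl(n+m+\sum_u(1+\deg u)N_u\bigr)$.
\end{proof}

\section{The Grace--Walsh--Szeg\H{o} theorem and the running time}\label{zeros}
By \eqref{pgf} and \eqref{gf-rc}, questions about running times are questions about the zeros of $\Phi_R$. Let $H$ be the open upper half-plane. A polynomial is \emph{stable} if it does not vanish when all its variables lie in $H$. We need the following case of the Grace--Walsh--Szeg\H{o} theorem, see \cite{RS}.

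\begin{theorem}[Grace--Walsh--Szeg\H{o}]\label{GWS}
Let $f$ be a symmetric multi-affine polynomial. If $f(\zeta,\dots,\zeta)\neq0$ for all $\zeta\in H$, then $f$ is stable.
\end{theorem}

The next statement comes from combining \eqref{det} with a lemma of Lieb and Sokal \cite{LS}, and we claim no novelty for it. A real stable polynomial attached to forests also appears in \cite{LL}. We give a proof in the manner of \cite{Br}, by substituting a variable together with its reciprocal.

\begin{lemma}\label{stable}
The polynomials $\Phi_R$ of Theorem \ref{id-forest} are stable.
\end{lemma}

\begin{proof}
The determinant in \eqref{det} is stable, because $B_R$ is real and symmetric. So it suffices to show that if $f$ is multi-affine and stable and $\beta>0$, then $g=(1-\beta\partial_u\partial_v)f$ is stable. Note that $g\not\equiv0$, since it has the same top-degree part as $f$.

Replace $t_u$ by $t_u+\zeta$ and $t_v$ by $t_v-\beta/\zeta$ in $f$, and multiply by $\zeta$. The result is
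$$
(\partial_uf)\,\zeta^2+g\,\zeta-\beta\,\partial_vf .
$$
It does not vanish when $\zeta$ and the $t$-variables lie in $H$, since $-\beta/\zeta\in H$. By Theorem \ref{GWS}, the polynomial
$$
(\partial_uf)\,\zeta_1\zeta_2+\tfrac12\,g\,(\zeta_1+\zeta_2)-\beta\,\partial_vf
$$
is stable. Put $\zeta_1=i\varepsilon$ and $\zeta_2=i/\varepsilon$, multiply by $-2i\varepsilon$, and let $\varepsilon\to0$. The limit is $g$, which is therefore stable by Hurwitz' theorem.
\end{proof}

Part (i) below is the counterpart of a known property of Wilson's algorithm \cite{Ma}, in which the rates are eigenvalues of a Laplacian.

\begin{theorem}\label{law}
Run the forest algorithm with $R_0=\emptyset$.
\begin{itemize}
\item[(i)] Let each step from $u$ last an independent exponential time of rate $s_u$. Then the total duration is distributed as a sum of $n$ independent exponential variables. Their rates are the negatives of the zeros of $\sum_F\beta^F\prod_T(1+\theta|T|)$, as a polynomial in $\theta$.
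\item[(ii)] Let $N=\sum_uN_u$ and $M=\EE N$. Let $\sigma^2$ be the expectation of $\sum_T(\sum_{u\in T}s_u)^2$ in the arboreal gas, so that $\sigma\leq M$. Then
$$
\PP\bigl(N\geq M+\sigma(\sqrt{2y}+y)\bigr)\leq e^{-y}\qquad(y>0).
$$
\end{itemize}
\end{theorem}

\begin{proof}
Let $\mathbf a$ be a positive vector. The polynomial $\Phi_\emptyset(\bs+\theta\mathbf a)$ has degree $n$ and positive coefficients, by Theorem \ref{id-forest}. It has no zeros in $H$, by Lemma \ref{stable}. Hence
$$
\Phi_\emptyset(\bs+\theta\mathbf a)=Z(\emptyset)\prod_{i=1}^n(1+\mu_i\theta)\qquad\text{with all }\mu_i>0.
$$

For (i), take $\mathbf a=\one$. By \eqref{pgf}, the Laplace transform of the duration is $Z(\emptyset)/\Phi_\emptyset(\bs+\theta\one)=\prod_i(1+\mu_i\theta)^{-1}$.

For (ii), take $\mathbf a=\bs$. Comparing the coefficients of $\theta$ and $\theta^2$ in \eqref{eq-forest} gives $\sum\mu_i=M$ and $\sum\mu_i^2=\sigma^2$. By \eqref{pgf},
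$$
\EE z^N=\prod_i\bigl(1-\mu_i(1-1/z)\bigr)^{-1}\qquad(0<z\leq1).
$$
Let $0<\lambda<1/\sigma$. Since $1-e^{-\lambda}\leq\lambda$, the right side has no pole in $[1,e^\lambda]$. By Pringsheim's theorem the identity persists at $z=e^\lambda$. Thus
$$
\log\EE e^{\lambda(N-M)}\leq\sum_i\bigl(-\log(1-\lambda\mu_i)-\lambda\mu_i\bigr)\leq\frac{\lambda^2\sigma^2}{2(1-\lambda\sigma)} .
$$
Now apply Markov's inequality with $\lambda\sigma=\sqrt{2y}/(1+\sqrt{2y})$.
\end{proof}

For the random-cluster model the implication runs the other way: the algorithm gives a zero-free region of Lee--Yang type.

\begin{proposition}
Let $0<q\leq1$. If $|t_u|\geq1$ for all $u$, then
$$
\sum_{A\subseteq E}\PP_p(A)\prod_{C}\Bigl(q-1+\prod_{u\in C}t_u\Bigr)\neq0,
$$
where $C$ runs over the components of $(V,A)$.
\end{proposition}

\begin{proof}
By \eqref{eq-rc}, the sum equals $\Phi_\emptyset(\bt)$. Since all $N_u\geq1$, the power series $g(\bz)=\EE\prod_uz_u^{N_u-1}$ converges absolutely on the closed unit polydisc. By \eqref{gf-rc}, the product of $g$ with the polynomial $\bz^V\Phi_\emptyset(\one/\bz)$ equals $Z(\emptyset)$ on $(0,1]^V$. It therefore equals $Z(\emptyset)\neq0$ on the whole closed polydisc.
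\end{proof}

\section{Applications and examples}\label{apps}
A single run also yields an unbiased estimate of the logarithm of the partition function. We treat both algorithms together, with $s_u=1$ for the cluster algorithm.

As in the proofs above, a run consists of nested calls, and each call consists of attempts. Every $u\notin R_0$ has exactly one \emph{surviving} call, the one whose result is never discarded. Let $K_u$ be the number of attempts in that call. In the forest algorithm, $K_u$ is the number of steps from $u$ since $u$ was last put on the path. Define
$$
X=\sum_{u\notin R_0}\ \sum_{j=1}^{K_u-1}\frac1j .
$$

\begin{theorem}\label{count}
We have $\EE X=\sum_{u\notin R_0}\log s_u-\log Z(R_0)$ and $\operatorname{Var}X\leq\pi^2n/6$. Hence $\lceil7n/\varepsilon^2\rceil$ independent runs determine $Z(R_0)$ within a factor $e^{\pm\varepsilon}$, with probability at least $3/4$.
\end{theorem}

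\begin{proof}
Let $R_u$ be the set $R$ with which the surviving call at $u$ is made. Its attempts succeed with probability $\alpha_u=Z(R_u)/(s_uZ(R_u+u))$. In the order of the surviving calls, the sets $R_u$ grow one vertex at a time. So $\prod_u\alpha_u=Z(R_0)/\prod_{u\notin R_0} s_u$, whatever the results of the calls are.

In any call, the number of attempts is independent of what happens in the successful attempt. Success depends on the inner calls only through their results. By induction on the depth of nesting, conditionally on the results of all surviving calls, the $K_u$ are independent and $\PP(K_u>j)=(1-\alpha_u)^j$.

Put $x=1-\alpha_u$. The inner sum in $X$ has conditional mean $\sum_{j\geq1}x^j/j=-\log\alpha_u$. Its conditional second moment is
$$
\sum_{i,j\geq1}\frac{x^{\max(i,j)}}{ij}=\log^2(1-x)+\sum_{j\geq1}\frac{x^j}{j^2}.
$$
So the conditional mean of $X$ is constant, and its conditional variance is at most $\pi^2n/6$. The last statement is Chebyshev's inequality.
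\end{proof}

Thus the number of forests of a graph can be approximated in expected time $O(n(n+m)\varepsilon^{-2})$. The same bound holds for the random-cluster partition function with fixed $0<q\leq1$.

\begin{example}
Starting from $R_0=\{r\}$ can save time. For forests, $\EE N_u$ is then $s_u$ times the probability that $u$ and $r$ lie in different trees. For the uniform forest of $K_n$, this probability equals the probability of containing the edge $ur$, which is at most $2/n$. So at most $2(n-1)$ steps are needed on average.
\end{example}

\begin{example}
For the cluster algorithm with $R_0=\{r\}$,
$$
\EE N_u=\phi_{p,q}(u\leftrightarrow r)+q^{-1}\phi_{p,q}(u\not\leftrightarrow r).
$$
Opening an edge $e$ between two different components multiplies the weight by $p_e/(q(1-p_e))$. Hence the ends of $e$ are disconnected with probability at most $q(1-p_e)/p_e$. Therefore
$$
\EE N_u\leq1+\sum_{e\in P}\frac{1-p_e}{p_e}
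$$
for any path $P$ from $u$ to $r$. This bound does not depend on $q$.
\end{example}

\begin{remark}
Since the output is independent of $(N_u)$, a run can be abandoned and restarted without bias. Restart whenever $\sum_u(1+\deg u)N_u$ exceeds twice its mean. The cluster algorithm then finishes in time $O(k(n+m)/q)$ with probability at least $1-2^{-k}$.
\end{remark}

\section{Negative cluster weights and strong orientations}\label{neg}
Let $G$ be connected, and let $T_G$ be its Tutte polynomial. Then $T_G(0,2)$ is the number of strongly connected orientations of $G$. It is not known to us whether $T_G(a,b)$ has a fully polynomial randomized approximation scheme when $0\leq a<1<b$; compare \cite{GJ}. Karger \cite{Ka} gave one for graphs of edge-connectivity at least a suitable multiple of $\log n$. The next theorem covers all graphs of diameter $O(\log n)$, and in particular expanders of bounded degree.

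\begin{theorem}\label{tutte}
Let $0\leq a<1<b$, and let $G$ be connected with diameter $\Delta$. Then $T_G(a,b)$ can be computed within a factor $e^{\pm\varepsilon}$, with probability at least $3/4$, in expected time
$$
O\Bigl(nm\,\varepsilon^{-2}\Bigl(\frac b{b-1}\Bigr)^{\Delta}\Bigr).
$$
\end{theorem}

\begin{proof}
Contracting a bridge removes a factor $a$ from $T_G$ and does not increase $\Delta$. So we may assume that $G$ is bridgeless. Put
$$
p=1-\frac1b,\qquad q=(a-1)(b-1)<0,\qquad q'=p+q(1-p)=ap\in[0,1).
$$
For $R\neq\emptyset$, let $G/R$ be obtained by identifying the vertices of $R$ and keeping all edges. The subset expansion of the Tutte polynomial gives
\begin{equation}\label{ZT}
Z(R)=b^{-m}(b-1)^{n-|R|}\,T_{G/R}(a,b).
\end{equation}
This is positive, since $G/R$ is bridgeless. Theorem \ref{id-rc} holds for all real $q$, so $\Phi_R(\bt)>0$ when $R\neq\emptyset$ and all $t_u\geq1$.

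Take $R_0=\{r\}$, and let $L$ be a breadth-first order of $G$ from $r$. The \emph{parent} of $u$ is the vertex from which $u$ is visited. If $u$ is taken from $L$, its parent is its breadth-first predecessor. Call the arc from $u$ to its parent the \emph{parent arc} of $u$.

The head of a parent arc is already marked, so parent arcs do not affect the search. The parent arc of $u$ leaves $S_u$, and it leaves no other set $S_v$. Call a record with its parent arcs omitted a \emph{reduced record}. Sum $\pi(\gamma)$ over all records with a given reduced record. The parent arc of $u$ contributes the factor $1$ if some other arc leaves $S_u$, and the factor $p+q(1-p)=q'$ if not. So the sum is non-negative. Summing in the same way over the parent arcs of $S\setminus\{x\}$ in the definition of $w_x(S)$ shows that $w(S)\geq0$.

Now modify $\Visit$ in two ways: parent arcs are never drawn, and $q$ is replaced by $q'$ in step (3). The proof of \eqref{record} applies to the modified procedure, with reduced records and the summed weights. The only point to check is the weight of failure. It now carries the factor $1-q'=(1-q)(1-p)$. This is the factor $1-q$ in $w_x(S)$, multiplied by the probability that the parent arc of $x$ is absent. So the weight of failure is again $1-\Phi_R/(t_x\Phi_{R+x})$.

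Consequently the modified algorithm stops almost surely, Theorem \ref{count} holds for it, and
$$
\EE N_u=Z(\{r,u\})/Z(\{r\}).
$$

It remains to bound this ratio. Let $R\neq\emptyset$ and $v\notin R$. Since $w\geq0$, \eqref{rec-rc} gives $Z(R)\leq Z(R+v)$. Suppose that an edge $e$ joins $v$ to $R$. It is neither a loop nor a bridge of $G/R$, so deletion and contraction give
$$
T_{G/R}\geq T_{(G/R)/e}=b^{-1}\,T_{G/(R+v)}
$$
at the point $(a,b)$. By \eqref{ZT}, $Z(R+v)\leq Z(R)/p$. If $P$ is the vertex set of a shortest path from $r$ to $u$, it follows that
$$
Z(\{r,u\})\leq Z(P)\leq p^{-\Delta}Z(\{r\}).
$$
Each run therefore takes expected time $O(mp^{-\Delta})$, and Theorem \ref{count} and \eqref{ZT} complete the proof.
\end{proof}

We have not been able to remove the dependence on the diameter. A positive answer to the following problem would also, by duality, give an approximation scheme for the number of acyclic orientations of planar graphs.

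\begin{problem}
Can the visits be ordered, or cut short once their outcome is certain, so that the algorithm of Theorem \ref{tutte} runs in polynomial expected time on all graphs?
\end{problem}

\end{document}
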